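# The full Mordell–Lang conjecture in positive characteristic, for semiabelian varieties and for Drinfeld modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Mordell–Lang conjecture of Abramovich and Voloch for arbitrary subgroups of finite rank of semiabelian varieties in characteristic $p$, including $p$-power division points. We also prove Denis's Mordell–Lang conjecture for powers of any Drinfeld module of generic characteristic and any submodule of finite rank. Both proofs rest on an elementary descent lemma for linear relations of small height.

## 1. Introduction

Throughout, $k=\overline{\mathbb F}_p$, and $\mathbb K$ is an algebraically closed field of characteristic $p$. Subvarieties and algebraic subgroups are closed and reduced, and we identify them with their sets of points. "Dense" means Zariski dense.

Following Moosa and Scanlon [MS], Ghioca [G1] proved Mordell–Lang theorems for semiabelian varieties and Drinfeld modules, when the ambient group is defined over a finite field and the subgroup or submodule is finitely generated. Behind that work are two general conjectures from 1992, which concern non-constant groups and require only finite rank. We prove both.

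### 1.1. Semiabelian varieties

An irreducible subvariety $X$ of a semiabelian variety $G/\mathbb K$ is *special* if it is a translate of $f^{-1}(X_0)$. Here $f:G'\to G_0$ is a surjective homomorphism from a semiabelian subvariety $G'\subset G$, and both the semiabelian variety $G_0$ and its subvariety $X_0$ are defined over $k$.

**Theorem A** (conjecture of Abramovich and Voloch [AV]; see [GM]). *Let $G$ be a semiabelian variety over $\mathbb K$, let $X\subset G$ be an irreducible subvariety, and let $\Gamma\subset G(\mathbb K)$ be a subgroup with $\dim_{\mathbb Q}(\Gamma\otimes\mathbb Q)<\infty$. If $X\cap\Gamma$ is dense in $X$, then $X$ is special.*

The previously known results are as follows.

- Hrushovski [H] proved the theorem when $\Gamma\otimes\mathbb Z_{(p)}$ is a finitely generated $\mathbb Z_{(p)}$-module. This excludes unbounded division by $p$.
- Pink and Rössler [PR] and Scanlon [S2] proved it for torsion groups.
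- Ghioca and Moosa [GM] proved it for $G$ defined over $k$. They reduced the general case to points over the perfect closure $K^{\rm perf}$ of a finitely generated field $K$.
- Further cases follow from Kim's theorem on curves [K], and from criteria of Rössler [R] and Ambrosi [A] for the $K^{\rm perf}$-points of an abelian variety to be finitely generated. Such finite generation fails in general.

We prove a stronger statement that includes points of small height (Theorem 3.6). Liu [L] recently proved its counterpart over function fields of characteristic zero.

### 1.2. Drinfeld modules

Let $A$ be the ring of elements of a global function field of characteristic $p$ that are regular outside a fixed place $\infty$. Let $\tau$ be the $p$-power map, and let $\phi:A\to\mathbb K\{\tau\}$ be a Drinfeld module of generic characteristic. It acts diagonally on $\mathbb G_a^g$. An *algebraic submodule* is a connected $A$-stable algebraic subgroup. An $A$-module $\Gamma$ has *finite rank* if $\Gamma\otimes_A\operatorname{Frac}A$ is finite dimensional.

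**Theorem B** (conjecture of Denis [D]; see [G3]). *Let $X\subset\mathbb G_a^g$ be a subvariety over $\mathbb K$, and let $\Gamma\subset\mathbb K^g$ be an $A$-submodule of finite rank. There are algebraic submodules $B_1,\dots,B_l$ and points $\gamma_i\in\Gamma$ such that*
$$X\cap\Gamma=\bigcup_{i=1}^l(\gamma_i+B_i)\cap\Gamma .$$

The previously known results are as follows.

- Scanlon [S1] proved the case of rank zero.
- Ghioca [G2, G3] proved finiteness statements when $\phi$ cannot be defined over a global function field and $X$ contains no translate of a positive dimensional algebraic subgroup.
- Over global function fields, Ghioca and Tucker [GT] treated finitely generated modules of rank one, and their division hulls when $X$ is a curve.

Theorem B concerns powers of one Drinfeld module. For products of modules of different ranks, the same statement is false. Take $\chi=\theta^{1/p}+\tau$ with $\theta$ transcendental, and let $t$ act on $\mathbb G_a^2$ by $(\chi^p,\theta+\tau)$. Since $\tau\chi=(\theta+\tau)\tau$, the subgroup $y=x^p$ contains infinitely many torsion points. It is not a submodule (compare [PZ]).

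### 1.3. Inputs and method

Theorem A uses Hrushovski's theorem and the geometric Bogomolov theorem. For abelian varieties the latter is the published theorem of Xie and Yuan [XY]. For general semiabelian varieties we use the preprint of Luo and Yu [LY]; see [LLY] for another approach. The new point is that translates of $X$ of bounded height cut out only finitely many subsets of $G(K)$, whatever their fields of definition.

Theorem B uses Scanlon's theorem and Zywina's open image theorem for the Galois representation $\rho$ of $\phi$ at $\infty$. The new point is that if $x\in X\cap\Gamma$ has large height, then $X$ contains points close in height to $\rho(\sigma)x$. A gap principle then produces a stabilizer. This is reminiscent of Lang's use of Galois homotheties for torsion points and of Mumford's gap principle.

## 2. Heights and descent

Fix $n\ge1$. Let $K_0=\mathbb F_p(u_1,\dots,u_n)$, and let $\Omega$ be an algebraic closure of $K_0$. The data in either theorem are defined over the algebraic closure of a finitely generated field, so they can be defined over such an $\Omega$. From now on $K$ denotes a finite extension of $K_0$ in $\Omega$.

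For $0\ne v\in\Omega^N$, let $H(v)$ be the projective Weil height attached to the prime divisors of $\mathbb P^n$, weighted by degree. If the entries of $v$ are coprime polynomials in the $u_i$, then $H(v)$ is their maximal total degree. Put $h(y)=H(1,y)$ for a tuple $y$. Heights of polynomials are those of their coefficient vectors. The height $H(W)$ of a linear subspace is that of its Plücker vector.

All places are non-archimedean, so the following standard facts have no error terms.

**(H1)** Heights are invariant under $\operatorname{Aut}(\Omega/K_0)$, and Frobenius multiplies them by $p$. A projective space has only finitely many points of bounded height and bounded degree over $K_0$.

**(H2)** We have $H(y)\le h(y)$ and $h(y+y')\le h(y,y')\le h(y)+h(y')$. For a tuple $P$ of polynomials of degree at most $d$, we have $h(P(y))\le h(P)+d\,h(y)$. A root of a nonzero polynomial $P$ in one variable has height at most $H(P)$. For a finite sum over integers $i\le e$,
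$$h\Big(\sum_i c_i\,y^{p^i}\Big)\le h(c)+p^e h(y),\tag{1}$$
where powers of a tuple are taken coordinatewise.

**(H3)** We have $H(W)=H(W^\perp)$, and $H(W)\le\sum H(v_i)$ for any basis $(v_i)$ of $W$. Each vector $v$ of the reduced echelon basis of $W$ satisfies $h(v)\le H(W)$.

For a subfield $L\subset\Omega$, let $\langle v\rangle_L$ be the smallest subspace of $\Omega^N$ that contains $v$ and has a basis in $L^N$. Equivalently,
$$\langle v\rangle_L^\perp\ \text{ is spanned by }\ \{a\in L^N: v\cdot a=0\}.\tag{2}$$
In particular, if a polynomial $P$ vanishes at an $L$-rational point, so does every element of $\langle P\rangle_L$. For a power $Q$ of $p$, write $K^{(Q)}=\{a^Q:a\in K\}$.

**Lemma 2.1 (descent).** *There is a constant $\kappa$, depending only on $K$, such that for all $N$, all nonzero $v\in\Omega^N$ and all powers $Q$ of $p$,*
$$H\big(\langle v\rangle_{K^{(Q)}}\big)\le\kappa N^3\,(H(v)+Q).$$

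*Proof.* Frobenius is an automorphism of $\Omega$ that scales heights, so it suffices to treat $Q=1$.

First suppose $K=K_0$. The span $W$ of the conjugates of $v$ has height at most $NH(v)$. Its reduced echelon basis is fixed by $\operatorname{Aut}(\Omega/K_0)$, so it has entries in $K_0^{1/q}$ for some power $q$ of $p$. Scale each basis vector $v'$ to have coprime entries in $\mathbb F_p[u_1^{1/q},\dots,u_n^{1/q}]$. These entries have degree at most $NH(v)$ in the $u_i$. Write
$$v'=\sum_{0\le\alpha_i<q}u^{\alpha/q}\,v'_\alpha,\qquad v'_\alpha\in\mathbb F_p[u_1,\dots,u_n]^N .$$
Each $v'_\alpha$ has degree at most $NH(v)$. The monomials $u^{\alpha/q}$ are linearly independent over $K_0$, so the vectors $v'_\alpha$ together span $\langle v\rangle_{K_0}$. Hence
$$H(\langle v\rangle_{K_0})\le N^2H(v).$$

In general, let $e=(e_1,\dots,e_\delta)$ be a basis of $K/K_0$. Write $a\in K^N$ as $\sum e_ia_i$ with $a_i\in K_0^N$. Then $v\cdot a=0$ if and only if $(a_i)_i$ is orthogonal to $(e_iv)_i\in\Omega^{N\delta}$, a vector of height $H(v)+H(e)$. By the first case, (2) and (H3), the $K_0$-space of such $(a_i)_i$ has a basis of vectors with
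$$h\le \beta:=(N\delta)^2(H(v)+H(e)).$$
The corresponding vectors $a$ span $\langle v\rangle_K^\perp$ and satisfy $h(a)\le\beta+h(e)$. Thus $H(\langle v\rangle_K)\le N(\beta+h(e))$. ∎

**Lemma 2.2.** *Given $g$ and $d$, there is a constant $\kappa'$ with the following property. Suppose that some polynomials over $\Omega$ in $g$ variables, each of degree at most $d$ and with $h\le\beta$, have a common zero. Then they have a common zero $s$ with $h(s)\le\kappa'\beta$.*

*Proof.* We may assume there are exactly $\binom{g+d}{d}$ polynomials. The tuple $c$ of all their coefficients then has $h(c)\le\binom{g+d}{d}\beta$.

Over any algebraically closed field of characteristic $p$, a solvable system of this shape has a solution $s$ algebraic over $\mathbb F_p(c)$. That is, there are polynomials $R_1,\dots,R_g$ over $\mathbb F_p$ with $R_i(c,\cdot)\neq0$ and $R_i(c,s_i)=0$. By the compactness theorem, the $R_i$ can be chosen from a finite set depending only on $p,g,d$. Now apply (H2). ∎

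## 3. Proof of Theorem A

Algebraic subgroups and homomorphisms of semiabelian varieties do not change under extension of an algebraically closed ground field. Consequently, being special does not depend on that field. We may therefore work over $\Omega$. Adjoining further variables $u_i$ does not change heights, so we assume $n\ge\dim G$.

The canonical height on $G(\Omega)$ is $\hat h=\hat h_1+\hat h_2$. The term $\hat h_2$ is a Néron–Tate height on the abelian quotient, for a symmetric ample line bundle. The term $\hat h_1$ is attached to the boundary of the standard compactification. Locally it is a sum of absolute values of real-valued homomorphisms (see [V, §2] and [LY, §2]). Thus
$$\|x\|=\hat h_1(x)+\hat h_2(x)^{1/2}$$
satisfies $\|x+y\|\le\|x\|+\|y\|$ and $\|ax\|=|a|\,\|x\|$ for $a\in\mathbb Z$. Sets that are bounded for $\|\cdot\|$ have bounded Weil height in a suitable projective embedding of $G$. On $G^m$ we use the sum of the heights of the coordinates.

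We use the following two results.

**Theorem 3.1** ([H]). *An irreducible subvariety of $G$ that has dense intersection with a finitely generated subgroup is special.*

**Theorem 3.2** ([XY] for abelian varieties; [LY, Theorem 1.1] in general). *Let $Y\subset G$ be irreducible, and suppose that $\{y\in Y:\hat h(y)<\varepsilon\}$ is dense in $Y$ for every $\varepsilon>0$. Let $S$ be the identity component of the stabilizer of $Y$. Then $Y/S$ is a torsion translate of $f(Y_0)$, where $f:G_0\to G/S$ is a homomorphism with finite kernel, and the semiabelian variety $G_0$ and its subvariety $Y_0$ are defined over $k$.*

Call a subvariety *tame* if it has dense intersection with some finitely generated subgroup of $G(\Omega)$. By Theorem 3.1, it suffices to show that $X$ is tame.

**Lemma 3.3.**

*(a) Tameness is preserved by finite unions, passage to irreducible components, translations, closures of sums, closures of images under homomorphisms, and preimages under surjective homomorphisms.*

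*(b) A subvariety $Y_0\subset G_0$ of dimension at most $n$ is tame if both $Y_0$ and $G_0$ are defined over $k$.*

*Proof.* (a) Only preimages need an argument. First, every algebraic subgroup $S\subset G$ has a dense finitely generated subgroup. Indeed, choose a finitely generated subgroup that meets every component of $S$ and whose closure $S'$ has maximal dimension. If $S'\neq S$, then $S/S'$ is a nonzero semiabelian variety. It has points of unbounded height, hence a non-torsion point. This contradicts maximality.

To treat a preimage, take such a subgroup of the kernel and adjoin lifts of generators of the given group in the target.

(b) Assume that $Y_0$ is irreducible, and that $Y_0$ and $G_0$ are defined over $\mathbb F_q$. Let $F$ be the $q$-Frobenius endomorphism, and let $y\in Y_0(\Omega)$ be generic over $k$. The group $\mathbb Z[F]y$ is finitely generated, since $F$ is integral over $\mathbb Z$.

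Consider the closure of $\{F^iy:i\ge0\}$. Its components of maximal dimension are permuted by $F$, so they are defined over $k$. Each contains some $F^iy$, which is generic in $Y_0$ over $k$. So the closure is $Y_0$. ∎

**Proposition 3.4.** *Suppose $G$ and its projective embedding are defined over $K$. Let $\Sigma\subset G(\Omega)$ have bounded height. Then only finitely many distinct sets occur among the sets $(X-s)\cap G(K)$ with $s\in\Sigma$.*

*Proof.* The set $\{(y,s):y+s\in X\}$ is cut out in $G\times G$ by finitely many bihomogeneous polynomials $P_i(y,s)$. For $s\in\Sigma$, the nonzero forms $P_i(\cdot,s)$ have bounded degree and height. By Lemma 2.1 and (H1), there are only finitely many possibilities for the spaces $\langle P_i(\cdot,s)\rangle_K$. By (2), the set $(X-s)\cap G(K)$ is the set of common zeros of these spaces in $G(K)$. ∎

The next proof uses the difference map of Faltings and Zhang.

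**Proposition 3.5.** *Let $T\subset G$ be irreducible. Suppose that $T$ has dense subsets of arbitrarily small diameter for $\|\cdot\|$. Then $T$ is tame.*

*Proof.* Let $Y_m\subset G^m$ be the closure of the image of
$$\alpha_m:T^{m+1}\to G^m,\qquad(t_0,\dots,t_m)\mapsto(t_1-t_0,\dots,t_m-t_0).$$
By hypothesis, Theorem 3.2 applies to $Y_m$.

Let $\mathrm{pr}:Y_m\to Y_{m-1}$ forget the last coordinate. Its fibre over $\alpha_{m-1}(t_0,\dots,t_{m-1})$ contains a copy of $T-t_0$. Thus $\dim Y_m-\dim Y_{m-1}\ge\dim T$. Since $\dim Y_m\le(m+1)\dim T$ for all $m$, equality holds for some $m\geq2$. Fix such an $m$. There is a dense open set $U\subset Y_{m-1}$ over which every fibre of $\mathrm{pr}$ has a translate of $T$ as an irreducible component. It suffices to find one tame fibre over $U$.

Let $S$ be the identity component of the stabilizer of $Y_m$, and let $\pi:G^m\to G^m/S$ be the quotient map. Write $\pi(Y_m)=\xi+f(V_0)$, with $V_0\subset G_0$ defined over $k$, as in Theorem 3.2. The points of $Y_m$ lying over $\xi+f(V_0(k))$ are dense. Choose such a point $y$ with $\mathrm{pr}(y)\in U$, and write $\pi(y)=\xi+f(y_0)$ with $y_0\in V_0(k)$.

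Put $J=\{0\}^{m-1}\times G$. The fibre through $y$, translated by $-y$, is
$$J\cap(Y_m-y)=(\pi|_J)^{-1}\big(f(V)\big),\qquad V=(V_0-y_0)\cap f^{-1}(\pi(J)).$$
The algebraic subgroup $f^{-1}(\pi(J))$ of $G_0$ is defined over $k$, so $V$ is too. Also $\dim V\le\dim G\le n$, because $f$ has finite kernel. By Lemma 3.3, the fibre is tame. ∎

**Theorem 3.6.** *Let $X\subset G$ be irreducible, and let $\Gamma\subset G(\Omega)$ have finite rank. Put $B_\varepsilon=\{s:\|s\|<\varepsilon\}$. If $X\cap(\Gamma+B_\varepsilon)$ is dense in $X$ for every $\varepsilon>0$, then $X$ is special.*

*Proof.* Choose $\gamma_1,\dots,\gamma_r\in\Gamma$ giving a basis of $\Gamma\otimes\mathbb Q$. Let $\Gamma_0$ be the group they generate. Choose $K$ so that $G$, its embedding and the $\gamma_i$ are defined over $K$.

Let $\Sigma$ be the set of elements of $\Gamma$ whose coordinates in this basis lie in $[0,1)$. Then $\Gamma=\Gamma_0+\Sigma$. For each $\varepsilon>0$, the set $\Sigma_\varepsilon=\Sigma+B_\varepsilon$ is covered by finitely many balls of radius $2\varepsilon$.

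By Proposition 3.4, the closures of the sets $(X-s)\cap\Gamma_0$, for $s\in\Sigma_1$, have altogether only finitely many irreducible components $Z_1,\dots,Z_l$. Each $Z_i$ is tame.

Consider the closure of $\{s\in\Sigma_\varepsilon:Z_i+s\subset X\}$. It decreases as $\varepsilon$ decreases, so it equals a fixed subvariety $T_i$ for all small $\varepsilon$. For such $\varepsilon\le1$,
$$X\cap(\Gamma+B_\varepsilon)\subset\bigcup_i(Z_i+T_i)\subset X .$$
Hence $X=\overline{Z_i+T}$ for some $i$ and some irreducible component $T$ of $T_i$.

The set $T\cap\Sigma_\varepsilon$ is dense in $T$ for every $\varepsilon>0$. Since $T$ is irreducible, its intersection with one ball of radius $2\varepsilon$ is dense. By Proposition 3.5, $T$ is tame. Therefore $X$ is tame, and it is special by Theorem 3.1. ∎

Theorem A follows at once.

## 4. Drinfeld modules: reductions

We work over $\Omega$. Passing to the components of the closure of $X\cap\Gamma$, we see that Theorem B amounts to the following assertion.

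$(\ast)$ *If $X$ is irreducible and $X\cap\Gamma$ is dense in $X$, then $X$ is a translate of an algebraic submodule.*

### 4.1. Endomorphisms and stabilizers

The ring $\operatorname{End}(\phi)$ is commutative, and it does not change under extension of $\Omega$. Let $A'$ be its normalization. There is a Drinfeld $A'$-module $\phi'$ of generic characteristic with $\operatorname{End}(\phi')=A'$, and an isogeny $f:\phi\to\phi'|_A$; see [Go, §4.7].

Suppose $(\ast)$ holds for $\phi'$. Applying it to $f(X)$ and $A'f(\Gamma)$ shows that $f(X)$ is a translate of an algebraic submodule $B'$. Then $X$ is a translate of the identity component of $f^{-1}(B')$. So from now on we assume
$$\operatorname{End}(\phi)=A.$$

**Lemma 4.1.** *Let $B\subset\mathbb G_a^g$ be an algebraic submodule of dimension $e$ over an algebraically closed extension of $\Omega$. Then $B$ is the identity component of the kernel of a surjection $\mu:\mathbb G_a^g\to\mathbb G_a^{g-e}$ given by a matrix over $A$. In particular, $B$ is defined over $\Omega$.*

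*Proof.* Choose a coordinate projection $\pi:B\to\mathbb G_a^e$ that is an isomorphism on Lie algebras. It is an étale isogeny. Its kernel is a finite $A$-module, so it is killed by some $a\neq0$. Hence $\phi_a|_B=\iota\circ\pi$ for a homomorphism $\iota:\mathbb G_a^e\to\mathbb G_a^g$ with image $B$.

The map $\iota$ commutes with $A$, so it is a matrix over $A$. Choose a $(g-e)\times g$ matrix $\mu$ over $A$ of rank $g-e$ with $\mu\iota=0$. It defines a surjection whose kernel has dimension $e$ and contains $B$. ∎

We prove $(\ast)$ by induction on $g$. Suppose a nonzero algebraic submodule $B$ stabilizes $X$, and take $\mu$ as in the lemma. By induction, $\overline{\mu(X)}$ is a translate of an algebraic submodule. Its dimension is $\dim X-\dim B$. So $X$ is a component of its preimage, and $(\ast)$ follows.

We may therefore assume:
$$\text{no nonzero algebraic submodule stabilizes }X.\tag{3}$$
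We must show that $X$ is a point.

### 4.2. Division points

Let $\Theta\subset\Omega^g$ be the torsion submodule.

**Theorem 4.2** (Scanlon [S1]). *Assertion $(\ast)$ holds for $\Gamma=\Theta$, for every $g$.*

The statement for general $A$ follows from that for $\mathbb F_p[t]$ by applying the latter to each nonconstant $t\in A$.

The next lemma is an instance of the automatic uniformity principle of Hrushovski and Scanlon. Its application to division points follows an idea of Rössler, used for Drinfeld modules in [G3].

**Lemma 4.3.** *There are an integer $M$ and a finite set $\mathcal B$ of algebraic submodules with the following property. For every $x\in\Omega^g$, the set $(X-x)\cap\Theta$ is covered by at most $M$ translates of members of $\mathcal B$, each contained in $X-x$.*

*Proof.* All translates of $X$ are cut out by polynomials of degree at most some fixed $d$. Let $\nu(y)\in\Omega^N$ be the vector of monomials of degree at most $d$ in $y$. For $1\le e\le N$, let $V_e$ be the closure of the set of $(y_1,\dots,y_e,y)\in\Theta^{e+1}$ such that $\nu(y_1),\dots,\nu(y_e),\nu(y)$ are linearly dependent.

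By Theorem 4.2, each $V_e$ is a finite union of translates of algebraic submodules. So there are $M$ and $\mathcal B$ such that every fibre of every $V_e$ over $(y_1,\dots,y_e)$ is a union of at most $M$ translates of members of $\mathcal B$.

Suppose $(X-x)\cap\Theta$ is nonempty. Choose $y_1,\dots,y_e$ in this set so that the $\nu(y_i)$ form a basis of the span of its image under $\nu$. The fibre of $V_e$ over $(y_1,\dots,y_e)$ contains $(X-x)\cap\Theta$. For any $y$ in this fibre, $\nu(y)$ is a linear combination of the $\nu(y_i)$, so $y\in X-x$. ∎

**Lemma 4.4.** *Under (3), $X$ has dense intersection with a finitely generated submodule.*

*Proof.* Choose a finitely generated submodule $\Gamma_0\subset\Gamma$ with $\Gamma/\Gamma_0$ torsion. We first show that $\Gamma=\Gamma_0+\Sigma$ for a set $\Sigma$ of bounded height.

Fix a nonconstant $t\in A$. The canonical height $\hat h(x)=\lim h(\phi_{t^i}x)/\deg\phi_{t^i}$, where $\deg$ is the ordinary degree of a polynomial, is subadditive and equals $h+O(1)$. It satisfies $\hat h(\phi_ax)=\deg(\phi_a)\,\hat h(x)$ for $a\neq0$.

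Let $\gamma_1,\dots,\gamma_l$ generate $\Gamma_0$ over $\mathbb F_p[t]$. For $x\in\Gamma$, write $\phi_ax=\sum\phi_{a_i}\gamma_i$ with $a,a_i\in\mathbb F_p[t]$ and $a\ne0$. Divide with remainder, $a_i=aq_i+r_i$, and put $s=x-\sum\phi_{q_i}\gamma_i$. Then $\phi_as=\sum\phi_{r_i}\gamma_i$, so $\hat h(s)\le\sum\hat h(\gamma_i)$. This gives $\Sigma$.

By (3), the set
$$U=X\setminus\bigcup_{0\ne B\in\mathcal B}\{y:y+B\subset X\}$$
is open and dense in $X$. By Lemma 4.3, each set $U\cap(x+\Theta)$ has at most $M$ elements.

Choose $K$ so that $\phi$, $U$ and the points of $\Gamma_0$ are defined over $K$. A point $x\in U\cap\Gamma$ is separable over $K$, since $\phi$ has generic characteristic. Its conjugates lie in $U\cap(x+\Theta)$, so $[K(x):K]\le M$. Write $x=\gamma+s$ with $\gamma\in\Gamma_0$ and $s\in\Sigma$. Then $s$ has bounded height and degree, so there are only finitely many possibilities for $s$. Thus $U\cap\Gamma$ lies in a finitely generated module. ∎

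Theorem B now follows from the next result.

**Theorem 4.5.** *Assume $\operatorname{End}(\phi)=A$. Let $X\subset\mathbb G_a^g$ be irreducible of positive dimension, and suppose it has dense intersection with a finitely generated submodule $\Gamma$. Then a nonzero algebraic submodule stabilizes $X$.*

## 5. Proof of Theorem 4.5

Choose $K$ so that $\phi$ is defined over $K$ and $\Gamma\subset K^g$.

### 5.1. The Galois representation at infinity

For a perfect field $L$, let $L((\tau^{-1}))$ be the skew field of twisted Laurent series, with $\tau a=a^p\tau$. Give it the absolute value $|\xi|=p^{\deg_\tau\xi}$. Let $D$ be the centralizer of $\phi(A)$ in $\Omega((\tau^{-1}))$. It is a skew field containing $\phi(A)$, so it has arbitrarily small nonzero elements.

Fix a nonconstant $t\in A$, and put $\psi=\phi_t$ and $r=\deg_\tau\psi$. Solving for the coefficients recursively gives a series
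$$w=\sum_{i\ge0}w_i\tau^{-i},\quad w_i\in\Omega,\quad w_0\neq0,\qquad\text{with}\qquad\psi w=w\tau^r .$$
For $\sigma\in\operatorname{Aut}(\Omega/Kk)$, put
$$\rho(\sigma)=\sigma(w)\,w^{-1}.$$
Two choices of $w$ differ on the right by a series with coefficients in $k$, so $\rho$ does not depend on the choice. It is the restriction to the geometric Galois group of the representation constructed by J.-K. Yu, following Drinfeld; see [Z, §2].

**Theorem 5.1** (Zywina [Z, Theorem 1.1]). *Suppose $\phi$ has generic characteristic and $\operatorname{End}(\phi)=A$. For every finite extension $L/K$, the group $\rho(\operatorname{Aut}(\Omega/Lk))$ is an open subgroup of $D^\times$.*

Zywina states that the image of the Weil group of $L$ is open. The group above is the intersection of that image with the open subgroup $\{|\xi|=1\}$.

### 5.2. A point of infinitely large height

We use an ultrapower with a rescaled height, as in the theory of globally valued fields of Ben Yaacov and Hrushovski. No result of that theory is needed.

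Since $\Omega$ is countable, there is a sequence $x_j\in X\cap\Gamma$ that has only finitely many terms in each proper subvariety of $X$. By (H1), $h(x_j)\to\infty$. Fix a nonprincipal ultrafilter $\mathcal U$ on the indices. The ultrapower $\Omega^*$ is an algebraically closed extension of $\Omega$. For a tuple $y=(y_j)_j$ over $\Omega^*$, put
$$h^*(y)=\lim_{\mathcal U}\frac{h(y_j)}{h(x_j)}\in[0,\infty].$$
Define $H^*$ in the same way. Properties (H2) and (H3) and Lemma 2.2 pass to $h^*$ and $H^*$. By (H2),
$$E=\{a\in\Omega^*:h^*(a)=0\}$$
is an algebraically closed field containing $\Omega$.

The point $x=(x_j)_j$ is generic in $X$ over $\Omega$, and $h^*(x)=1$. Let $Y$ be the smallest subvariety of $\mathbb G_a^g$ defined over $E$ that contains $x$. It is geometrically irreducible and contained in $X$. Fix generators $f_1,\dots,f_l$ of its ideal over $E$, and a bound $d\ge1$ for their degrees. Let $S$ be the stabilizer of $Y$, an algebraic subgroup defined over $E$.

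**Lemma 5.2 (gap principle).** *There is $\eta>0$ such that, if $\lambda\in(\Omega^*)^g$ satisfies $h^*(\lambda)<\eta$ and $x+\lambda\in Y$, then $\lambda\in S$.*

*Proof.* Let $W_\varepsilon$ be the $\Omega^*$-span of the nonzero polynomials $P$ of degree at most $d$ with $P(x)=0$ and $H^*(P)\le\varepsilon$. By finite dimensionality, $W_\varepsilon$ equals a fixed space $W$ for all $\varepsilon$ in some interval $(0,\varepsilon_0]$.

By (H3), $H^*(W)\le\varepsilon\dim W$ for all these $\varepsilon$, so $H^*(W)=0$. The echelon basis of $W$ therefore has coefficients in $E$. Its members vanish at $x$, hence on $Y$.

Take $\eta=\varepsilon_0/d$. For $\lambda$ as in the statement, each polynomial $f_\nu(\,\cdot+\lambda)$ lies in $W_{\varepsilon_0}$, so it vanishes on $Y$. Thus $Y+\lambda\subset Y$, and hence $Y+\lambda=Y$. ∎

Let $\mathcal M$ be the separated completion of the group $\{a\in\Omega^*:h^*(a)<\infty\}$ for the pseudometric $h^*(a-a')$. The function $h^*$ on $g$-tuples extends continuously to $\mathcal M^g$.

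By (1), a Laurent polynomial $\xi$ in $\tau$ with coefficients in $E$ satisfies
$$h^*(\xi y)\le|\xi|\,h^*(y).\tag{4}$$
So the action of these polynomials extends by continuity, making $\mathcal M$ a left vector space over $E((\tau^{-1}))$. Inequality (4) continues to hold on $\mathcal M^g$. In particular, $\rho(\sigma)x\in\mathcal M^g$ is defined.

### 5.3. Moving the point

The next proposition is the main step.

**Proposition 5.3.** *There is a finite extension $L/K$ such that, for every $\sigma\in\operatorname{Aut}(\Omega/Lk)$, the element $\rho(\sigma)x$ is a limit in $\mathcal M^g$ of points of $Y(\Omega^*)$ with $h^*<\infty$.*

*Proof.* **Step 1: an expansion of $x$.** For each $e\geq1$, choose a finite set of representatives of $\Gamma/\psi^e\Gamma$. The diagonal action of $\psi^e$ extends to an endomorphism of $\mathbb P^g$ of degree $p^{re}$. So we can choose a number $\beta_e$ that bounds each of the following:

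- the number $p^{re}$;
- the heights of the chosen representatives;
- the height $h$ of the coefficient vector of $\psi^e$;
- $\sup_{z\in\Omega^g}|h(\psi^ez)-p^{re}h(z)|$.

Let $e_j\to\infty$ so slowly that $\beta_{e_j}/h(x_j)\to0$. Write $x_j=\psi^{e_j}(z_j)+\gamma_j$, where $z_j\in\Gamma$ and $\gamma_j$ is a chosen representative. Put
$$Q_j=p^{re_j},\qquad y_j=z_j^{Q_j},\qquad\psi^{e_j}\tau^{-re_j}=\sum_{i\ge0}b_{i,j}\tau^{-i}.$$
Let $y=(y_j)_j$, $b_i=(b_{i,j})_j$ and $b=\sum_{i\ge0}b_i\tau^{-i}$. Then $h^*(y)=1$ and $b_i\in E$. By (1), for every fixed $m\geq1$,
$$x=\sum_{i<m}b_i\,y^{p^{-i}}+s_m,\qquad h^*(s_m)\le p^{-m}.\tag{5}$$
In particular $x=by$ in $\mathcal M^g$.

**Step 2: an automorphism.** Let $C_m\subset\Omega^*$ be the ultraproduct of the fields $K^{(Q_j/p^m)}$. Let $C$ be the algebraic closure of $C_0$ in $\Omega^*$. It contains every $C_m$. The tuples $y^{p^{-i}}$ with $i<m$ have entries in $C_m$.

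Take a separating transcendence basis of $K/\mathbb F_p$. Its monomials with all exponents less than $Q_j$ are linearly independent over $K^{(Q_j)}$. Since $Q_j\to\infty$, this basis is algebraically independent over $C_0$, hence over $C$. As $k$ is algebraically closed, it follows that $\Omega$ and $C$ are linearly disjoint over $k$. So every $\sigma\in\operatorname{Aut}(\Omega/Kk)$ extends to an automorphism of $\Omega C$ that fixes $C$.

Let $c$ be the tuple of coefficients of $f_1,\dots,f_l$. The ideal of algebraic relations satisfied by $c$ over $\Omega C$ is finitely generated. Choose a finite extension $L/K$ such that a set of generators has coefficients in $LC$.

Fix $\sigma\in\operatorname{Aut}(\Omega/Lk)$. Its extension to $\Omega C$ preserves this ideal, so it extends to an automorphism of $\Omega C(c)$ that fixes $c$. Extend it further to an automorphism $\tilde\sigma$ of $\Omega^*$. Thus $\tilde\sigma$ fixes $C$ and every $f_\nu$. It need not preserve heights.

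From $\psi=w\tau^rw^{-1}$ we get
$$\psi^{e_j}\tau^{-re_j}=w\cdot\big(\tau^{re_j}w^{-1}\tau^{-re_j}\big).$$
The second factor is obtained by raising the coefficients of $w^{-1}$ to the power $Q_j$. For $a\in\Omega$, the element $(a^{Q_j})_j$ is algebraic over $C_0$, of degree at most $[K(a):K]$. Hence $b=wv$ for a series $v$ with coefficients in $C$. Therefore
$$b':=\tilde\sigma(b)=\sigma(w)v=\rho(\sigma)\,b.\tag{6}$$
In particular, the coefficients $b'_i=\tilde\sigma(b_i)$ lie in $E$.

**Step 3: descent of the equations.** Fix $m\geq1$. Introduce $g$-tuples of variables $T_0,\dots,T_{m-1}$. The polynomials of degree at most $d$ in these variables form a space of dimension $N_m\le(gm+1)^d$. In this space, consider
$$P_\nu(T)=f_\nu\Big(s_m+\sum_{i<m}b_iT_i\Big).$$
By (5), we have $h^*(P_\nu)\le dp^{-m}$, and $P_\nu$ vanishes at the $C_m$-rational point
$$\mathbf y=(y,y^{1/p},\dots,y^{1/p^{m-1}}).$$

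Represent $P_\nu$ by a sequence $(P_{\nu,j})_j$, and let $W_\nu$ be the ultraproduct of the spaces $\langle P_{\nu,j}\rangle_{K^{(Q_j/p^m)}}$. Then $W_\nu$ contains $P_\nu$ and has a basis over $C_m$. By (2), every element of $W_\nu$ vanishes at $\mathbf y$. Since $Q_j/h(x_j)\to0$, Lemma 2.1 gives
$$H^*(W_\nu)\le\varepsilon_m:=\kappa\,d\,(gm+1)^{3d}\,p^{-m}.$$
The loss from descent is polynomial in $m$, while the gain in (5) is exponential. So $\varepsilon_m\to0$.

**Step 4: a new remainder.** Consider
$$Z_m=\Big\{s\in(\Omega^*)^g:\ f_\nu\Big(s+\sum_{i<m}b_i'T_i\Big)\in W_\nu\ \text{ for all }\nu\Big\}.$$
The automorphism $\tilde\sigma$ fixes $f_\nu$ and preserves $W_\nu$. Applying it to the relation $P_\nu\in W_\nu$ shows that $\tilde\sigma(s_m)\in Z_m$. So $Z_m$ is nonempty.

The coefficients of $f_\nu(s+\sum b_i'T_i)$, as a polynomial in $T$, are polynomials in $s$ over $E$ of degree at most $d$. Pairing them with the echelon basis of $W_\nu^\perp$ gives equations for $Z_m$. Each equation has $g$ variables, degree at most $d$, and $h^*\le\varepsilon_m$. By Lemma 2.2, there is $s'_m\in Z_m$ with $h^*(s'_m)\le\kappa'\varepsilon_m$. The constant $\kappa'$ does not depend on $m$.

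Evaluating at $T=\mathbf y$ shows that
$$x^{(m)}:=s'_m+\sum_{i<m}b'_i\,y^{p^{-i}}$$
lies in $Y$. As $m\to\infty$, these points converge in $\mathcal M^g$ to $b'y$. By (6), this limit is $\rho(\sigma)by=\rho(\sigma)x$. ∎

### 5.4. The stabilizer

Let $\xi\in D$ be sufficiently small. Then $|\xi|<\eta$, and Theorem 5.1 gives $1+\xi=\rho(\sigma)$ for some $\sigma\in\operatorname{Aut}(\Omega/Lk)$. By Proposition 5.3, there are $\lambda_m$ with $x+\lambda_m\in Y$ and $\lambda_m\to\xi x$ in $\mathcal M^g$. By (4), $h^*(\xi x)<\eta$. So Lemma 5.2 gives $\lambda_m\in S$ for all large $m$.

Identify additive polynomials in $g$ variables over $E$ with elements of $E\{\tau\}^g$. They act continuously from $\mathcal M^g$ to $\mathcal M$. Put
$$I=\{\ell\in E\{\tau\}^g:\ \ell(\xi x)=0\text{ in }\mathcal M\text{ for all sufficiently small }\xi\in D\}.$$
This is a left $E\{\tau\}$-module. By the preceding paragraph, it contains every additive polynomial over $E$ that vanishes on $S$. It is also stable under $\ell\mapsto\ell\circ\phi_a$, because $\phi_a\in D$.

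Let $B$ be the common zero set of $I$. It is an $A$-stable algebraic subgroup. Every algebraic subgroup of $\mathbb G_a^g$ is cut out by additive polynomials, so $B\subset S$.

We claim that $\dim B>0$. Since $E\{\tau\}$ is a left principal ideal domain, $I$ is free of rank at most $g$. Suppose the rank is $g$. Then for each $i$, the module $I$ contains a nonzero additive polynomial in the $i$-th variable alone. So each coordinate of $x$ is killed in $\mathcal M$ by a nonzero element of the skew field $E((\tau^{-1}))$. This gives $x=0$ in $\mathcal M^g$, contradicting $h^*(x)=1$. Thus $B$ is defined by fewer than $g$ equations, and the claim follows.

The identity component $B^0$ is therefore a nonzero algebraic submodule. By Lemma 4.1, it is defined over $\Omega$. We have
$$x+B^0\subset Y\subset X.$$
The set $\{z:z+B^0\subset X\}$ is closed and defined over $\Omega$, and it contains the generic point $x$ of $X$. Hence it contains $X$, so $B^0$ stabilizes $X$.

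This proves Theorem 4.5, and with it Theorem B. ∎
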